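\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fL}{\mathfrak L}
\newcommand{\cW}{\mathcal W}
\newcommand{\del}{\partial}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\Der}{\operatorname{Der}}

\begin{document}

\title[Bounded graded Lie superalgebras]{Bounded Graded Lie Superalgebras and the Kac--van de Leur Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
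\subjclass[2020]{Primary 17B65, Secondary 17B68, 17B70, 16R10}

\begin{abstract}
A $\ZZ$-graded Lie superalgebra is bounded if its components have uniformly bounded dimension. We determine the simple bounded complex Lie superalgebras which are infinite in both directions and contain a graded $\mathrm{sl}(2)$-subalgebra acting non-integrably (Theorem \ref{thList}). Neither a Virasoro subalgebra nor any locality is assumed. As a result we prove the conjecture of Kac and van de Leur on the classification of superconformal algebras (Corollary \ref{corKL}).

The main step is to treat the adjoint representation as a bounded module in the sense of Penkov and Serganova. The Amitsur--Levitzki identity then forces its associated variety to contain a non-zero functional with finite dimensional coadjoint orbit.
\end{abstract}
\maketitle

\section{Introduction}

Simple $\ZZ$-graded Lie algebras of finite growth were classified by O. Mathieu, \cite{M1}, \cite{M2}. The corresponding problem for Lie superalgebras was raised by V. Kac and J. van de Leur, \cite{KL}, who singled out the \emph{superconformal algebras}. These are the simple Lie superalgebras which contain the Witt algebra (the centerless Virasoro algebra) with $\ad L_0$ diagonalizable, and which are graded with components of uniformly bounded dimension. The conjecture of \cite{KL}, amended after the discovery of $CK_6$ in \cite{ChK} and \cite{GLS}, states that every superconformal algebra belongs to one of the series $W$, $S$, $K$ of vector fields on a supercircle, or is $CK_6$.

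Several classifications come close to this conjecture. D. Fattori and V. Kac classified the finite simple Lie conformal superalgebras, \cite{FK}. This answers the question for algebras known in advance to be spanned by the modes of finitely many mutually local fields. Their work rests on Kac's classification of simple linearly compact Lie superalgebras, \cite{K}. The Jordan analogue of the conjecture was proved by V. Kac, C. Mart\'inez and E. Zelmanov, \cite{KMZ}, and bounded modules over the known superconformal algebras are studied in \cite{MMZ}. An abstract graded algebra, however, comes with neither fields nor a topology, and to the best of our knowledge the conjecture has remained open.

We prove it under a weaker hypothesis, in which the Witt algebra is replaced by a non-integrable $\mathrm{sl}(2)$-subalgebra. Our first main result, Theorem \ref{thCodim}, is that a simple bounded Lie superalgebra $\fg$ with such a subalgebra has a proper subalgebra of finite codimension. Our second main result, Theorem \ref{thMain}, reconstructs $\fg$ from the resulting completion. The explicit list is given in Theorem \ref{thList}. We make no claim about graded algebras without such an $\mathrm{sl}(2)$-subalgebra, so the more general problem of \cite{KL} on arbitrary finite growth is not settled here.

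The idea behind Theorem \ref{thCodim} is taken from I. Penkov and V. Serganova, \cite{PS}. They observed that a uniform bound on the multiplicities of a module places the Amitsur--Levitzki identity in its annihilator. They also showed that a bounded module has a small associated variety, which restricts the Lie algebra through the dimensions of its coadjoint orbits. We apply this to the adjoint module of $\fg$. Since $\fg$ is infinite dimensional, its associated variety could a priori be zero, and we exclude this by an estimate on traces. The recursion behind the estimate resembles that of Y. Zhu, \cite{Z}. The passage from polynomial identities to subalgebras of finite codimension goes back to Yu. Razmyslov, \cite{Ra}, and finite dimensional coadjoint orbits of the Witt algebra are studied in \cite{PeS}.

\section{Notation}

The ground field is $\CC$, and ``almost all'' means ``all but finitely many''. By $\fg=\bigoplus_{n\in\ZZ}\fg_n$ we denote a graded Lie superalgebra, by $\fe=\bigoplus\fe_n$ its even part, and by $D$ the derivation which acts on $\fg_n$ by $n$. We always assume that $\fg$ is \emph{bounded}: $\dim\fg_n\le C$ for all $n$. We call $\fg$ \emph{two-sided} if $\fg_n\ne0$ for infinitely many positive and infinitely many negative $n$. A \emph{M\"obius triple} is an $\mathrm{sl}(2)$-triple $(a_+,h,a_-)$ of even homogeneous elements such that $\deg a_+\neq0$ and $\ad a_+$ is not locally nilpotent on $\fg$.

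The standard filtration of $U=U(\fg)$ is denoted by $U^k$. We refer to $k$ as the \emph{order}, and reserve the word \emph{degree} for the grading which comes from $\fg$. Let $I\subset U$ be the annihilator of the adjoint module, and let $P=\mathrm{gr}\,I$. This is a Poisson ideal of $S^\cdot(\fg)$. Any $\lambda\in\fe^*$, extended by zero to the odd part, is a character of $S^\cdot(\fg)$. We put
\[
X:=\{\lambda\in\fe^*\,|\,P(\lambda)=0\},\qquad \omega_\lambda(a,b):=\lambda([a,b]).
\]
Since $S^\cdot(\fg)$ has countable dimension, the Nullstellensatz holds, and $\sqrt P$ is the ideal of $X$. It is stable under $\ad\fe$.

By $W(1|N)$ we denote the Lie superalgebra of formal vector fields in an even variable $x$ and odd variables $\xi_1,\dots,\xi_N$, and we set $W_1:=W(1|0)$. Thus $W(1|N)=E[[x]]$, where $E$ is the finite dimensional space of fields whose coefficients do not depend on $x$. Reduction modulo the odd variables is a homomorphism $\varphi:W(1|N)_{\bar0}\to W_1$. We write $\varepsilon:=\sum\xi_i\del_{\xi_i}$ and $\tau:=\xi_1\cdots\xi_N\del_x$.

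Let $D$ be an even derivation of a Lie superalgebra $\fs$, let $\theta$ be an automorphism commuting with $D$ such that $\theta^m=1$, and let $\zeta=e^{2\pi i/m}$. We put
\[
\fL(\fs,D,\theta):=\bigoplus_{n\in\ZZ}\{v\in\fs\,|\,Dv=nv,\ \theta v=\zeta^nv\}.
\]

\section{Preliminary Results}

We use the following known facts. Maps between linearly compact spaces are understood to be continuous.

\smallskip\noindent\textbf{(A)} (\cite{Gu}, \cite[\S2]{FK}) A non-abelian minimal closed ideal of a linearly compact Lie superalgebra is isomorphic to $\fs\hat\otimes(\CC[[y_1,\dots,y_a]]\otimes\Lambda)$, where $\fs$ is simple and linearly compact and $\Lambda$ is a finite dimensional Grassmann algebra.

\smallskip\noindent\textbf{(B)} (The realization theorem, see \cite{Sc}, \cite{K}.) An open subalgebra $\fr$ of codimension $(1|N)$ in a linearly compact Lie superalgebra determines a transitive homomorphism to $W(1|N)$ with isotropy subalgebra $\fr$. It is unique up to a change of coordinates.

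\smallskip\noindent\textbf{(C)} (\cite{K}) Let $\fs$ be an infinite dimensional simple linearly compact Lie superalgebra. Kac's list shows that there are two possibilities. In the first, $\fs_{\bar0}$ has a homomorphism to the formal vector fields in $r\geq2$ even variables whose image contains one of the Cartan type algebras $W_r,S_r,H_r,K_r$. In the second, $\fs$ is one of
\begin{equation}\label{eqOne}
W(1|N)\ (N\ne1),\quad S(1|N)\ (N\ge2),\quad K(1|N)\ (N\geq1),\quad E(1|6).
\end{equation}
In its standard realization an algebra \eqref{eqOne} is a closed subalgebra of $W(1|N)$. It contains $\del_x$ and $H=x\del_x+c\varepsilon$, where $c=1/N$ for $S(1|N)$ and $c=1/2$ otherwise. The operator $\ad\del_x$ is surjective on $\fs$, and the reduction $\pi:\fs_{\bar0}\to W_1$ is onto. We put $\fk:=\ker\pi$.

\smallskip\noindent\textbf{(D)} (\cite{K}, \cite{CaK}) For $\fs$ in \eqref{eqOne}, $\Der\fs=\fs\rtimes\fo$. Here $\fo=0$ unless $\fs=S(1|N)$. For $S(1|N)$ with $N\ge3$, $\fo=\CC\varepsilon+\CC\tau$. For $S(1|2)$, $\fo\simeq\mathrm{sl}(2)$ has $\CC\varepsilon+\CC\tau$ as a Borel subalgebra. The group $\mathrm{Aut}\,\fs$ is an extension of a reductive group $\CC^\times\cdot G_\fs$ by a prounipotent group, where $\CC^\times$ is generated by $H$. The group $G_\fs$ is $GL(N)$ for $W(1|N)$ and for $S(1|N)$ with $N\geq3$, $SO(4)$ for $S(1|2)$, $O(N)$ for $K(1|N)$, and $SO(6)$ for $E(1|6)$. Both $G_\fs$ and $\fo$ commute with $\del_x$ and $H$. An automorphism of finite order which is trivial on $\fs_{\bar0}/\fk$ is conjugate to an element of $G_\fs$.

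\smallskip\noindent\textbf{(E)} (\cite{R}, \cite{Bi}) Let $B$ be a module over both $\CC[t^{\pm1}]$ and $\Der\CC[t^{\pm1}]$, with the Leibniz rule. If $B$ is simple for the two actions together and is a weight module with finite multiplicities, then it is a module of tensor densities. That is, it has a basis $b_n=t^nb_0$ with $(t^{k+1}\del_t)b_n=(n+u+\mu k)b_{n+k}$ for some $u,\mu\in\CC$.

\begin{lemma}\label{leAL}
\begin{itemize}
\item[(a)] If $f_1,\dots,f_{2C}\in S^\cdot(\fe)$ have degree $0$, then $\mathrm{Pf}(\{f_i,f_j\})\in P$.
\item[(b)] If $u_1,\dots,u_{2C}\in S^\cdot(\fg)$ are odd of degree $r$, and $v_1,\dots,v_{2C}$ are odd of degree $-r$, then $v_1u_1\cdots v_{2C}u_{2C}\in P$.
\end{itemize}
\end{lemma}
\begin{proof}
By multilinearity we may assume that each element is homogeneous with respect to order. Lift it to an element of $U$ of the same order, degree and parity, denoted by the same letter. By the Amitsur--Levitzki theorem, \cite{AL}, the standard polynomial $s_{2p}$ vanishes on matrices of size at most $p$.

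(a) The element
\[
s_{2C}(f_1,\dots,f_{2C})=2^{-C}\sum_\sigma\sgn(\sigma)[f_{\sigma(1)},f_{\sigma(2)}]\cdots[f_{\sigma(2C-1)},f_{\sigma(2C)}]
\]
kills every $\fg_n$, so it lies in $I$. The symbol of the right-hand side is $C!\,\mathrm{Pf}(\{f_i,f_j\})$.

(b) Regard $u_i:\fg_n\to\fg_{n+r}$ and $v_i:\fg_{n+r}\to\fg_n$ as off-diagonal block operators on the external sum $\fg_n\oplus\fg_{n+r}$, and apply $s_{4C}$. Only words in which the $u$'s and $v$'s alternate survive. Hence
\[
\sum_{\sigma,\rho}\sgn(\sigma)\sgn(\rho)\,v_{\rho(1)}u_{\sigma(1)}\cdots v_{\rho(2C)}u_{\sigma(2C)}\in I.
\]
As all factors are odd, the symbol is $((2C)!)^2v_1u_1\cdots v_{2C}u_{2C}$.
\end{proof}

\begin{lemma}\label{leGrowth}
Let $\mathfrak b=\prod_{j\ge j_0}\mathfrak b_j$ be the completion of a graded Lie algebra with finite dimensional components. Let $\mathfrak a$ be the subalgebra generated by finitely many homogeneous elements of positive degree. If the closure of the image of a homomorphism $\fe\to\mathfrak b$ contains $\mathfrak a$, then $\sum_{j\le J}\dim\mathfrak a_j=O(J)$.
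\end{lemma}
\begin{proof}
Choose elements of $\fe$ whose images have the generators as lowest terms. They lie in $\bigoplus_{|n|\le n_0}\fe_n$ for some $n_0$. Choose a basis of $\bigoplus_{j\le J}\mathfrak a_j$ consisting of brackets of the generators. These brackets have length at most $J$. The same brackets of the chosen elements are linearly independent and lie in $\bigoplus_{|n|\le Jn_0}\fe_n$.
\end{proof}

\begin{lemma}\label{leOnce}
Let $\fs$ be as in \eqref{eqOne}. Any $\fs_{\bar0}$-homomorphism from a closed submodule of $\fk$ to $W_1$ is zero.
\end{lemma}
\begin{proof}
The image is a closed ideal of $W_1$, so it is $0$ or $W_1$. The eigenvalues of $H$ on $\fk$ are greater than $-1$, hence $H+1$ is invertible on any closed submodule of $\fk$. On $W_1$ it is not surjective.
\end{proof}

For a subspace $Y\subset E[[x]]$ put $Y^n:=Y\cap e^{nx}E$. For a submodule $R$ of the $\CC[\nu]$-module $E[\nu]$ put $R(n):=\{p(n)\,|\,p\in R\}$. An element $\psi\in E^*[\nu]$ defines a functional $\hat\psi(f):=(\psi(\del_x)f)(0)$ on $E[[x]]$, and $\hat\psi(e^{nx}v)=\psi(n)v$.

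\begin{lemma}\label{leClosed}
Closed $\del_x$-stable subspaces $Y\subset E[[x]]$ satisfy the descending chain condition. For each of them there is a direct summand $R_Y\subset E[\nu]$ such that $e^{nx}R_Y(n)\subset Y^n$ for all $n$, with equality for almost all $n$.
\end{lemma}
\begin{proof}
The continuous dual of $E[[x]]$ is the noetherian module $E^*[\nu]$, and $Y$ is the annihilator of a submodule. Let $R_Y$ be the annihilator of this submodule in $E[\nu]$.
\end{proof}

\section{First results on bounded Lie superalgebras}

Fix a Cartan subalgebra $\fh$ of $\fe_0$. The generalized $\fh$-weight spaces in the $\fg_n$ give a grading $\fg=\bigoplus\fg^\gamma$ by the \emph{weights} $\gamma=(n,\alpha)\in\ZZ\times\fh^*$. The even part of $\fg^0$ is $\fh$. Choose a norm on $\fh^*$ and put $|\gamma|:=|n|+\|\alpha\|$. For $w\in U$ let $t_w(\gamma)$ be the ordinary trace of the diagonal block of $w$ on $\fg^\gamma$.

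\begin{lemma}\label{leTrace}
If $w\in U^k$, then $t_w(\gamma)=O((1+|\gamma|)^k)$.
\end{lemma}
\begin{proof}
We use induction on $k$, the case $k=0$ being clear. We may assume that $w$ is a product of $k$ weight vectors, each even or odd. We may also assume that $w$ is even and of weight zero, as otherwise $t_w=0$. Modulo $U^{k-1}$ the factors can be permuted up to sign.

If all factors lie in $\fh$, they are simultaneously triangular on $\fg^\gamma$, and the estimate is clear. Otherwise write $w=uw'$, where the factor $u$ has weight $\beta$, and either $\beta\neq0$ or $u$ is odd. The trace of $uw'$ on $\fg^\gamma$ equals the trace of $w'u$ on $\fg^{\gamma-\beta}$. Moreover $w'u=\pm w+w''$ with $w''\in U^{k-1}$, the sign being negative for odd $u$. Therefore
\begin{equation}\label{eqRec}
t_w(\gamma)=\pm t_w(\gamma-\beta)+t_{w''}(\gamma-\beta).
\end{equation}
If $\beta=0$, this gives $2t_w=t_{w''}$.

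If $\beta\ne0$, iterate \eqref{eqRec} along the line $\gamma+\ZZ\beta$. When $\beta$ has degree zero, a zero weight space is reached in at most $C$ steps. When $\beta$ has degree $l\ne0$, a weight with $|n|\le|l|$ is reached in $O(1+|\gamma|)$ steps in the appropriate direction. Only finitely many weights with $|n|\le|l|$ occur in $\fg$, so $t_w$ is bounded on them. In both cases every step contributes $O((1+|\gamma|)^{k-1})$.
\end{proof}

\begin{lemma}\label{lePoint}
If $(a_+,h,a_-)$ is a M\"obius triple, there is $\lambda\in X$ with $\lambda(a_+)\lambda(a_-)\ne0$.
\end{lemma}
\begin{proof}
We have $\{a_-,\{a_+,a_+a_-\}\}=2a_+a_--h^2$. So if $a_+a_-$ vanishes on $X$, then $h\in\sqrt P$. Assume that this is the case. Then there is $i_0$ such that $h^i\in U^{i-1}+I$ for all $i\ge i_0$.

Choose a homogeneous generalized eigenvector $v$ of $\ad h$, with eigenvalue $b$, such that $v_j:=(\ad a_+)^jv\ne0$ for all $j$. The weights of the components of $v_j$ have norm $O(j)$. Let $M_j$ be the sum of the non-zero weight spaces which can be reached from these weights by successively adding weights of $\fe_0$. Then $M_j$ is $\fe_0$-stable and contains $v_j$. Since $\dim M_j\le C$, its weights also have norm $O(j)$. By Lemma \ref{leTrace},
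\[
\tr(h^i|M_j)=O(j^{i-1})\quad\text{for } i\ge i_0 .
\]
The spectral radius $\rho_j$ of $h$ on $M_j$ is at least $|b+2j|$. Along a subsequence, the eigenvalues divided by $\rho_j$ converge to a finite family of numbers. These numbers are not all zero, but their $i$-th power sums vanish for all $i\ge i_0$. By the Vandermonde determinant this is impossible.
\end{proof}

\begin{theorem}\label{thCodim}
If $\fg$ is bounded and has a M\"obius triple, there is a non-zero $\lambda\in\fe^*$ such that $\omega_\lambda$ has finite rank on $\fg$. In particular, if $\fg=[\fg,\fg]$, then $\fg$ has a proper subalgebra of finite codimension.
\end{theorem}
\begin{proof}
For $\lambda$ as in Lemma \ref{lePoint}, let $\ell\ZZ$, $\ell>0$, be the group generated by the $n$ with $\lambda(\fe_n)\neq0$. Choose $\lambda$ with $\ell$ minimal. Since such $n$ of both signs occur, they generate $\ell\ZZ$ as a monoid. Hence there are monomials $z_\pm\in S^\cdot(\fe)$ of degrees $\pm\ell$ with $z_\pm(\lambda)=1$.

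Consider first the even part. Let $a\in\fe_n$ with $n\notin\ell\ZZ$. By the minimality of $\ell$, the function $az_+a_+a_-$ vanishes on $X$. Apply $\ad b$ for $b\in\fe$ and evaluate at $\lambda$. As $\lambda(a)=0$, we obtain $\omega_\lambda(b,a)=0$.

If $a\in\fe_n$ with $n\in\ell\ZZ$, then the product of $a$ with a suitable power of $z_+$ or $z_-$ has degree $0$. Its differential at $\lambda$ equals $a$ modulo the span of $d_\lambda z_+$ and $d_\lambda z_-$. Now $\{f,f'\}(\lambda)=\omega_\lambda(d_\lambda f,d_\lambda f')$. By Lemma \ref{leAL}(a), $\omega_\lambda$ has rank less than $2C$ on the space of differentials of elements of degree $0$. Therefore it has finite rank on $\fe$.

Assume now that $\omega_\lambda$ has infinite rank on the odd part. It pairs degrees congruent to $r$ modulo $\ell$ only with degrees congruent to $-r$. Thus for some $r$ there are $4C$ odd homogeneous elements $b_1,\dots,b_{4C}$, linearly independent modulo the radical of $\omega_\lambda$, half of them with degree congruent to $r$ and half with degree congruent to $-r$. After multiplication by powers of $z_\pm$ their degrees become exactly $r$ and $-r$. Lemma \ref{leAL}(b) gives
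\[
f:=b_1\cdots b_{4C}\,z\in P,
\]
where $z$ is a monomial in $z_\pm$. Choose odd $c_i\in\fg$ with $\omega_\lambda(c_i,b_j)=\delta_{ij}$, apply $\ad c_1\cdots\ad c_{4C}$ to $f$, and evaluate at $\lambda$. The only terms which survive are those in which each derivation hits one of the $b_j$. The result is $\pm1$, contrary to $\lambda\in X$.

The radical of $\omega_\lambda$ is a subalgebra of finite codimension. It is proper if $\fg=[\fg,\fg]$.
\end{proof}

\section{A construction of a completion}

In this section and the next, $\fg$ is simple, bounded and two-sided, and has a M\"obius triple.

\begin{theorem}\label{thCompl}
The algebra $\fg$ is a dense subalgebra of one of the algebras $\fs$ in \eqref{eqOne}, and $D$ extends to a derivation of $\fs$.
\end{theorem}
\begin{proof}
By Theorem \ref{thCodim}, $\tilde\fg:=\CC D\ltimes\fg$ has subalgebras of finite codimension which do not contain $\fg$. Let $\fq$ be one of minimal codimension. Put $\fq_0:=\fq$ and $\fq_{j+1}:=\{a\in\fq_j\,|\,[a,\tilde\fg]\subset\fq_j\}$. The $\fq_j$ are ideals of $\fq$ of finite codimension, and $L:=\varprojlim\tilde\fg/\fq_j$ is a linearly compact Lie superalgebra. Being simple, $\fg$ embeds in $L$. We denote closures in $L$ by a bar.

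Let $Z\subset\bar\fg$ be a non-zero closed ideal of $L$. Then $Z\not\subset\bar\fq$, so the minimality of $\fq$ gives $\bar\fg\subset\bar\fq+Z$. Consequently $Z+(\bar\fg\cap\bar\fq_j)$ is an open ideal of $\bar\fg$. It contains $\fg$, because $\fg$ has no proper ideals of finite codimension. As $j$ is arbitrary, $Z=\bar\fg$. By (A),
\[
\bar\fg\simeq\fs\hat\otimes(\CC[[y_1,\dots,y_a]]\otimes\Lambda).
\]
The projection of $\fg$ to $\fs$ is dense, hence injective, so $\fs$ is infinite dimensional.

The positive part of a Cartan type algebra in $r$ variables is finitely generated, and the sum of its first $J$ components has dimension of order $J^r$. Lemma \ref{leGrowth} therefore excludes the first possibility in (C).

If $a>0$, then $\fe$ has a dense image in $W_1\hat\otimes\CC[[y]]$. Put $\deg x=1$, $\deg y=2$. The elements $x^2\del_x$, $x^3\del_x$, $y\del_x$ have positive degrees and generate all $y^ix^j\del_x$ with $i+j\ge2$. This contradicts Lemma \ref{leGrowth}, so $a=0$.

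Finally, the kernel $Z$ of $\bar\fg\to\fs$ is a nilpotent ideal. If brackets of $p$ elements of $Z$ vanish, then applying $D^p$ shows that brackets of $p$ elements of $DZ$ lie in $Z$. So the image of $DZ$ is a nilpotent ideal of $\fs$, hence zero. Thus $Z$ is an ideal of $L$, and $Z=0$.
\end{proof}

\begin{lemma}\label{leReal}
For some $N'$ there is a closed embedding $\fs\subset W(1|N')$ such that $D=\ad\del_x$, and such that $\varphi$ maps $\fs_{\bar0}$ onto $W_1$ with kernel $\fk$.
\end{lemma}
\begin{proof}
The restriction of $\pi\circ D$ to $\fk$ is an $\fs_{\bar0}$-homomorphism, so it is zero by Lemma \ref{leOnce}. Hence $D$ induces a derivation of $W_1$. This derivation is inner, and $\pi$ extends to the even part of $\tilde\fs:=\CC D\ltimes\fs$. Put
\[
\fr_{\bar0}:=\pi^{-1}(x\CC[[x]]\del_x),\qquad \fr_{\bar1}:=\{u\in\fs_{\bar1}\,|\,[u,\fs_{\bar1}]\subset\fr_{\bar0}\}.
\]
By the Jacobi identity, $\fr$ is an open subalgebra of $\tilde\fs$, of some codimension $(1|N')$. Apply (B). The resulting homomorphism is injective on $\fs$. By the uniqueness in (B), $\varphi$ and $\pi$ differ by a change of coordinate.

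Suppose that the vector field $D$ vanishes at the origin. Then it preserves the filtration of $W(1|N')$ by order of vanishing. Its eigenvalues lie in $F+c\ZZ_{\ge0}$, where $F$ is finite and $c$ is the coefficient of $x\del_x$ in $\varphi(D)$. This is impossible, since $\fg$ is two-sided. So $D$ does not vanish at the origin, and a change of coordinates turns it into $\del_x$.
\end{proof}

We use this realization until the end of Section \ref{secPoly}. In it, $\fg_n\subset e^{nx}E$.

\begin{lemma}\label{leWitt}
For some $m>0$, $\varphi(\fe)$ equals $V:=\bigoplus_{n\in m\ZZ}\CC e^{nx}\del_x$. The automorphism of $\fg$ which acts on $\fg_n$ by $\zeta^n$, $\zeta=e^{2\pi i/m}$, extends to an automorphism $\theta$ of $\fs$. It commutes with $D$ and is trivial on $\fs_{\bar0}/\fk$.
\end{lemma}
\begin{proof}
By Lemma \ref{leClosed}, the closure of $\bigoplus_{n\ge j}\fg_n$ does not depend on $j$ for large $j$. It is therefore a non-zero closed ideal of $\fs$, and equals $\fs$. The same holds for $n\le-j$. So the set $\Sigma:=\{n\,|\,\varphi(\fe_n)\ne0\}$ is unbounded in both directions. It contains the sum of any two of its distinct elements.

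Let $m\ZZ$ be the group generated by $\Sigma$. Consider the integers $k$ such that $j+k\in\Sigma$ for all $j\in\Sigma$ with $|j|$ large. They form a monoid which contains $\Sigma$, and hence $m\ZZ$. Thus $\Sigma$ contains almost all multiples of $m$. Every multiple of $m$ is a sum of two distinct such multiples, so $\Sigma=m\ZZ$.

Let $\Gamma\subset\fs\times\fs$ be the closure of the graph of the given automorphism of $\fg$. It projects onto both factors. We have $\varphi(u)=\varphi(v)$ for all even $(u,v)\in\Gamma$, so $\Gamma\ne\fs\times\fs$. As $\fs$ is simple, $\Gamma$ meets both factors trivially. Hence it is the graph of an automorphism $\theta$, which has the stated properties by density.
\end{proof}

\section{On Polynomial Sections}\label{secPoly}

We now know that $\fg\subset\fL(\fs,D,\theta)$. However, nothing so far prevents the subspace $e^{-nx}\fg_n\subset E$ from depending on $n$ in an irregular way. We will show that the dependence is polynomial on each residue class modulo $m$. The key is the multiplicity of the simple graded $\fe$-module $V$.

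\begin{lemma}\label{leSubq}
The module $V$ is not a graded subquotient of the $\fe$-module $\bigoplus_{n\in\ZZ}\fk^n$.
\end{lemma}
\begin{proof}
Put $\mathcal O:=\CC[e^{\pm x}]$ and $\cW:=\mathcal O\otimes E$. Filter $\cW$ by the powers of the ideal generated by the odd variables. This finite filtration is stable under all even vector fields in $\cW$, and on its quotients
\begin{equation}\label{eqLeib}
[a,fb]=\varphi(a)(f)\,b+f[a,b]\qquad(f\in\mathcal O).
\end{equation}
Refine its even part to a filtration by subspaces $\mathcal O\otimes F_i$ whose quotients are simple as graded modules over $\mathcal O$ and $\fe$ together.

Let $B=\mathcal O\otimes\bar B$ be one of these quotients, and identify each $B_n$ with $\bar B$. If $a\in\fe_k$ and $\varphi(a)=c_ae^{kx}\del_x$, then $a$ acts from $B_n$ to $B_{n+k}$ as $c_an+A_a$, where $A_a\in\mathrm{End}\,\bar B$. The operators $A_a$ act irreducibly on $\bar B$. Assume that $V\simeq M'/M$ for graded $\fe$-submodules $M\subset M'\subset B$.

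We show first that $\fn:=\fe\cap\fk$ acts trivially on $B$. Take $a\in\fe_m$ with $c_a=1$. Since $(n+A_a)M_n\subset M_{n+m}$, the dimension of $M_n$ is eventually constant on each residue class. So $M_{n+m}=(1+A_a/n)M_n$ for large $n$, and likewise for $M'$. Choose a sequence $n_i\to\infty$ in $m\ZZ$ such that $M_{n_i+r}$ and $M'_{n_i+r}$ converge in the Grassmannians of $\bar B$ for $0\le r<m$. They then converge for all $r$, and the limits $\bar M_r\subset\bar M'_r$ depend only on $r$ modulo $m$. We have $\bar M_0\ne\bar M_0'$, and $A_v\bar M'_r\subset\bar M_{r+k}$ for $v\in\fn_k$.

Thus $\bar B\otimes\CC[\ZZ/m\ZZ]$, on which $v\in\fn_k$ acts by $A_v$ and the shift by $k$, has a non-zero trivial $\fn$-subquotient. This module is the sum of $m$ copies of $\bar B$, with $v$ acting on the $j$-th copy by $\zeta^{jk}A_v$. In each copy the image of $\fn$ is the span $\bar\fn$ of the $A_v$. Hence $\bar B$ has a trivial composition factor over $\bar\fn$. The formula $A_{[a,v]}=c_akA_v+[A_a,A_v]$ shows that $\bar\fn$ is an ideal in the irreducible Lie algebra generated by the $A_a$. So it acts semisimply, and its invariants form a non-zero submodule. Therefore $\bar\fn=0$.

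Now $\bigoplus_{n\in m\ZZ}B_n$ is a graded simple module over $\CC[t^{\pm1}]$ and $V=\Der\CC[t^{\pm1}]$, where $t=e^{mx}$. By Schur's lemma, $\del_x$ acts on $B_n$ by $n$ plus a constant. By (E) this is a module of tensor densities. Since it has $V$ as a graded subquotient, comparison of the actions gives $u=0$ and $\mu=-1$. Hence $B\simeq\mathcal O\del_x$ over both $\mathcal O$ and $\fe$.

Suppose finally that $V$ is a subquotient of $\bigoplus\fk^n$. Then for some $i$ it is a subquotient of the image of $(\bigoplus\fk^n)\cap(\mathcal O\otimes F_i)$ in the corresponding quotient $B$. By density, the spaces $F_i[[x]]$ are $\fs_{\bar0}$-stable and $\bar B[[x]]\simeq W_1$ as an $\fs_{\bar0}$-module. We obtain a non-zero homomorphism $\fk\cap F_i[[x]]\to W_1$, contrary to Lemma \ref{leOnce}.
\end{proof}

For $r\in\ZZ/m\ZZ$ put
\[
R_r:=\{p\in E[\nu]\,|\,e^{nx}p(n)\in\fg_n\text{ for all }n\equiv r\}.
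\]

\begin{lemma}\label{leField}
We have $\fg_n=e^{nx}R_r(n)$ for all $n\equiv r$.
\end{lemma}
\begin{proof}
Let $U_0$ be the degree zero part of $U(\fe)$. Any $c\in U_0$ acts on $e^{nx}E$ by a matrix which is polynomial in $n$, and on $\CC e^{nx}\del_x\subset W_1$ by a polynomial $\chi_c(n)$. A simple graded module with non-zero component of degree $0$ is determined by this component as a $U_0$-module. Hence, by Lemma \ref{leSubq}, $V_0$ is not a composition factor of the $U_0$-module $\fk^0$. By the density theorem we can choose $c$ with $\chi_c(0)=1$ which is nilpotent on $\fk^0$.

Let $q(\nu,T)$ be the characteristic polynomial of $c$ on the free module $R_\fk$ of Lemma \ref{leClosed}. The polynomial $q(\nu,\chi_c(\nu))$ is non-zero at $\nu=0$. For almost all $n$, the operator $q(n,c)$ kills $\fk^n$.

By Lemmas \ref{leClosed} and \ref{leWitt}, there is $b\in R_{\fs_{\bar0}}$ such that $\varphi(e^{nx}b(n))\ne0$ for almost all $n$. For $n\in m\ZZ$ choose $u_n\in\fe_n$ with the same image under $\varphi$. Then $e^{nx}b(n)-u_n\in\fk^n$. So for almost all $n\in m\ZZ$,
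\[
q(n,c)\,e^{nx}b(n)=q(n,c)\,u_n\in\fg_n .
\]
The left-hand side is $e^{nx}$ times a polynomial in $n$, and its image under $\varphi$ is non-zero for almost all $n$. Multiplying by a scalar polynomial which vanishes at the exceptional $n$, we obtain $R_0\ne0$.

If $u\in\fg_k$ and $p\in R_r$, then $n\mapsto e^{-nx}[u,e^{(n-k)x}p(n-k)]$ belongs to $R_{r+k}$. Hence the spaces $e^{nx}R_r(n)$, $n\equiv r$, span a non-zero ideal of $\fg$.
\end{proof}

\begin{theorem}\label{thMain}
We have $\fg=[\fL,\fL]$, where $\fL=\fL(\fs,D,\theta)$.
\end{theorem}
\begin{proof}
Let $\bar R_r$ be the smallest direct summand of $E[\nu]$ containing $R_r$. Then $\bar R_r(n)=R_r(n)$ for almost all $n$. Let $\psi\in E^*[\nu]$ annihilate $R_r$, and let $\mathrm{pr}_r$ be the projection of $\fs$ onto the $\zeta^r$-eigenspace of $\theta$. By Lemma \ref{leField}, the continuous functional $\hat\psi\circ\mathrm{pr}_r$ vanishes on $\fg$, hence on $\fs$. It follows that $\fL_n\subset e^{nx}\bar R_r(n)$ for all $n\equiv r$.

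Take $p\in\bar R_r$, $p'\in\bar R_{r'}$ and an integer $s\equiv r+r'$. The function
\[
n\mapsto[e^{nx}p(n),e^{(s-n)x}p'(s-n)]\in e^{sx}E
\]
is polynomial. It takes values in $\fg_s$ for almost all $n\equiv r$, and therefore for all $n$. Thus $[\fL,\fL]\subset\fg=[\fg,\fg]\subset[\fL,\fL]$.
\end{proof}

\section{Classification of superconformal algebras}

We now return to the standard realizations of the algebras \eqref{eqOne}.

\begin{theorem}\label{thList}
Let $\fg$ be a simple bounded two-sided $\ZZ$-graded Lie superalgebra with a M\"obius triple. Then, as an ungraded Lie superalgebra, $\fg$ is isomorphic to the derived algebra of one of the following:
\begin{itemize}
\item[(1)] $\fL(W(1|N),\del_x,1)$, $N\ne1$;
\item[(2)] $\fL(S(1|N),\del_x+\alpha\varepsilon,1)$, $N\ge2$, $\alpha\in\CC$;
\item[(3)] $\fL(K(1|N),\del_x,\theta)$, $N\geq1$, where $\theta=1$, or $\theta\in O(N)$ is a reflection and $m=2$;
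\item[(4)] $\fL(E(1|6),\del_x,1)$;
\item[(5)] $\fL(S(1|N),\del_x+\tau,1)$, $N\ge2$ even.
\end{itemize}
Here $m=1$ whenever $\theta=1$.
\end{theorem}

In the coordinate $t=e^x$, case (1) is the algebra $W(N)$ of all Laurent polynomial vector fields. In case (2), the coordinates $t$ and $e^{-\alpha x}\xi_i$ identify the derived algebra with the algebra $S(N;\gamma)$ of \cite{KL}, attached to the volume form with density $t^\gamma$, $\gamma=-1-N\alpha$. Case (3) gives the two forms of the contact algebra $K(N)$, including $K'(4)$ and $W(1)\simeq K(2)$. Case (4) is $CK_6$. Case (5) corresponds to the conformal superalgebra $\tilde S_N$ of \cite{FK}.

\begin{proof}
By Theorem \ref{thMain} it remains to normalize $(D,\theta)$. By Lemmas \ref{leReal} and \ref{leWitt}, $\pi(D)$ does not vanish at the origin and $\theta$ is trivial on $\fs_{\bar0}/\fk$. By (D) we may assume that $\theta\in G_\fs$.

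We first normalize $D$, as in \cite{FK}, but keeping $\theta$ fixed. After conjugation by an element of $\CC^\times$, we have $D=\del_x+\delta+D'$. Here $\delta\in\fo$ and $D'\in\fs$ are even and $\theta$-invariant, and the components of $D'$ have $H$-eigenvalues greater than $-1$. If the lowest component has eigenvalue $j$, it equals $[\del_x,u]$ for an even $u\in\fs$ of eigenvalue $j+1>0$. By averaging we can take $u$ to be $\theta$-invariant. Conjugation by $\exp(\ad u)$ removes this component and changes only higher ones. The process converges, so we may assume that $D=\del_x+\delta$.

Next we normalize $\theta$. Let $J$ be the derivation given by a cocharacter of $G_\fs$ commuting with $\delta$ and $\theta$. Decomposing into $J$-eigenspaces, we see that
\[
\fL(\fs,D,\theta)=\fL(\fs,D-J,\theta\zeta^{-J})
\]
as ungraded algebras. If $\fs\ne K(1|N)$, the centralizer of $\delta$ in $G_\fs$ is connected. Then $\theta$ lies in a torus of this centralizer, and $\theta=\zeta^J$ for some $J$. If $\fs=K(1|N)$, the same applies to $\theta\in SO(N)$. Otherwise $\theta$ is the product of a reflection and an element of a torus of the complementary $SO(N-1)$. So we may assume that $\theta$ is the identity or a reflection. Rescaling $D$, we arrange that $m=1$ or $m=2$ respectively, and we normalize $D$ again.

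Finally, $\delta\ne0$ only for $S(1|N)$. By an automorphism fixing $\del_x$, the element $\delta$ is conjugate either to a multiple of $\varepsilon$ or, for even $N$, to $\tau$.
\end{proof}

These steps change the class of $D$ in $\fo$ only by conjugation, by scaling, and by adding a commuting semisimple element. Hence case (5) arises only if the class of the original $D$ is not semisimple.

\begin{corollary}\label{corKL}
Let $\fg$ be a simple Lie superalgebra containing the Witt algebra, with its standard basis $L_k$, $k\in\ZZ$. Assume that one of the following holds:
\begin{itemize}
\item[(a)] $\fg$ has a bounded $\ZZ$-grading in which all $L_k$ are homogeneous;
\item[(b)] $\ad L_0$ is diagonalizable, and its eigenvalues have bounded multiplicities and lie in finitely many cosets of $\ZZ$.
\end{itemize}
Then $\fg$ is one of the algebras of Theorem \ref{thList}. If $\ad L_0$ is diagonalizable, then $\fg$ is $W(N)$, $S(N;\gamma)$, one of the two forms of $K(N)$ (or $K'(4)$), or $CK_6$. In particular, the conjecture of Kac and van de Leur holds.
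\end{corollary}
\begin{proof}
In case (b), the eigenvalues generate a free abelian group of finite rank. Any homomorphism from this group to $\ZZ$ which is non-zero at $1$ is injective on each coset of $\ZZ$, and so defines a grading as in (a).

In case (a), $\deg L_k=k\deg L_1$, and $\deg L_1\neq0$ by boundedness. So $\fg$ is two-sided. Suitable multiples of $L_1,L_0,L_{-1}$ form a M\"obius triple, since $(\ad L_1)^jL_2\ne0$ for all $j$. Theorem \ref{thList} applies.

Assume that $\ad L_0$ is diagonalizable, and use the realization of Lemma \ref{leReal}. By \eqref{eqLeib}, an even field $v\in E$ with $\varphi(v)=0$ acts on the quotients of the filtration of $\cW$ by matrices independent of $n$. So it has only finitely many eigenvalues on $\fg$. Therefore $\varphi(L_0)\ne0$, and $\varphi(v)=0$ for $v:=D-cL_0$ with a suitable $c$. This $v$ is diagonalizable on $\fg$, being a difference of commuting diagonalizable operators. Hence it satisfies a polynomial with simple roots on $\fg$, and by density on $\fs$. Then $\ad v$ is diagonalizable on $\Der\fs/\fs$. Since $v$ and $D$ have the same class in $\fo$, case (5) does not arise.
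\end{proof}

Some restriction on the cosets in (b) is necessary. For a dense subgroup $\Gamma\subset\CC$ containing $1$, the generalized Witt algebra with basis $L_\gamma$, $\gamma\in\Gamma$, is simple and has one-dimensional $L_0$-eigenspaces.

\begin{thebibliography}{MMZ}
\bibitem[AL]{AL} S. A. Amitsur, J. Levitzki, Minimal identities for algebras, Proc. AMS \textbf{1} (1950), 449--463.
\bibitem[Bi]{Bi} Y. Billig, Jet modules, Canad. J. Math. \textbf{59} (2007), 712--729.
\bibitem[CaK]{CaK} N. Cantarini, V. G. Kac, Automorphisms and forms of simple infinite-dimensional linearly compact Lie superalgebras, Int. J. Geom. Methods Mod. Phys. \textbf{3} (2006), 845--867.
\bibitem[ChK]{ChK} S.-J. Cheng, V. G. Kac, A new $N=6$ superconformal algebra, Comm. Math. Phys. \textbf{186} (1997), 219--231.
\bibitem[FK]{FK} D. Fattori, V. G. Kac, Classification of finite simple Lie conformal superalgebras, J. Algebra \textbf{258} (2002), 23--59.
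\bibitem[GLS]{GLS} P. Grozman, D. Leites, I. Shchepochkina, Lie superalgebras of string theories, Acta Math. Vietnam. \textbf{26} (2001), 27--63.
\bibitem[Gu]{Gu} V. Guillemin, A Jordan--H\"older decomposition for a certain class of infinite dimensional Lie algebras, J. Differential Geom. \textbf{2} (1968), 313--345.
\bibitem[K]{K} V. G. Kac, Classification of infinite-dimensional simple linearly compact Lie superalgebras, Adv. Math. \textbf{139} (1998), 1--55.
\bibitem[KL]{KL} V. G. Kac, J. W. van de Leur, On classification of superconformal algebras, Strings '88, World Scientific, 1989, 77--106.
\bibitem[KMZ]{KMZ} V. G. Kac, C. Mart\'inez, E. Zelmanov, Graded simple Jordan superalgebras of growth one, Mem. AMS \textbf{150} (2001), no. 711.
\bibitem[M1]{M1} O. Mathieu, Classification des alg\`ebres de Lie gradu\'ees simples de croissance $\le1$, Invent. Math. \textbf{86} (1986), 371--426.
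\bibitem[M2]{M2} O. Mathieu, Classification of simple graded Lie algebras of finite growth, Invent. Math. \textbf{108} (1992), 455--519.
\bibitem[MMZ]{MMZ} C. Mart\'inez, O. Mathieu, E. Zelmanov, Cuspidal modules over superconformal algebras of rank $\ge1$, preprint, 2025.
\bibitem[PeS]{PeS} A. Petukhov, S. Sierra, The Poisson spectrum of the symmetric algebra of the Virasoro algebra, Compositio Math. \textbf{159} (2023), 933--984.
\bibitem[PS]{PS} I. Penkov, V. Serganova, Bounded generalized Harish-Chandra modules, arXiv preprint, October 2007.
\bibitem[R]{R} S. Eswara Rao, Partial classification of modules for Lie algebra of diffeomorphisms of $d$-dimensional torus, J. Math. Phys. \textbf{45} (2004), 3322--3333.
\bibitem[Ra]{Ra} Yu. P. Razmyslov, Identities of algebras and their representations, Transl. Math. Monogr. 138, AMS, 1994.
\bibitem[Sc]{Sc} M. Scheunert, The theory of Lie superalgebras, Lecture Notes in Math. 716, Springer-Verlag, 1979.
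\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex operator algebras, J. AMS \textbf{9} (1996), 237--302.
\end{thebibliography}
\end{document}
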